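\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem*{thmd}{Theorem~D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\zfc{\textup{\textsf{ZFC}}}
\newcommand\ch{\textup{\textsf{CH}}}
\newcommand\pfa{\textup{\textsf{PFA}}}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\renewcommand\mid{\mathrel{|}\allowbreak}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\clop}{Clop}

\title{A separable Dowker space in ZFC}
\author{Claude}
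\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove in $\zfc$ that there is a separable normal space whose product with the unit interval is not normal.
This answers one of Rudin's questions on small Dowker spaces.

The main tool is a transformation, defined by labeled walks on ordinals like those of Rinot and Zhang,
that sends finite blocks of $\omega_2\times\omega$ to single points.
It also shows that if the continuum hypothesis fails, then $\beta\omega$ has a dense Dowker subspace of size $\aleph_2$.
\end{abstract}
\maketitle

\section{Introduction}

Dowker's theorem \cite{dowker} determines when normality survives multiplication by the unit interval:
for a normal space $X$, the product $X\times[0,1]$ is normal iff $X$ is countably paracompact.
A normal space for which these conditions fail is called a \emph{Dowker space}.
Twenty years passed before Rudin \cite{rudin} found one in $\zfc$.
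Her space is large, and she went on to ask for small examples:
first countable, separable, realcompact, or of small cardinality (see the opening of \cite{weiss}).

Much has since been learned about cardinality.
There are $\zfc$ examples of size $2^{\aleph_0}$, due to Balogh \cite{balogh},
of size $\aleph_{\omega+1}$, due to Kojman and Shelah \cite{ks},
and, by the recent preprint \cite{pspace}, of size $\aleph_2$.
None of these is separable. Balogh's space has continuum many isolated points,
and the others are $P$-spaces, in which every countable set is closed.
Separable Dowker spaces have been obtained from additional hypotheses:
by Rudin \cite{rudinsep} from a Souslin tree,
by Juh\'asz, Kunen and Rudin \cite{jkr} from the continuum hypothesis ($\ch$),
and by Weiss \cite{weiss} from Martin's axiom together with a diamond at the continuum.

In this paper, we show that no additional hypothesis is needed.

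\begin{thma} There exists a separable Dowker space.
It may be taken to be collectionwise normal, of countable extent,
and of cardinality and weight at most $\aleph_2$.
\end{thma}

Small cardinality alone does not lead to Theorem~A.
By Jones' lemma, if $2^{\aleph_0}<2^{\aleph_1}$, then no separable normal space has an uncountable closed discrete subset.
So we need a Dowker space in which every uncountable set accumulates.
We shall build one in which, of any two disjoint closed sets, one is Lindel\"of.

Our main tool resembles the transformations of Rinot and Zhang \cite{rz}.
These are maps on $[\kappa]^2$ that send whole rectangles $a\times b$, drawn from any large family of disjoint blocks,
to single points of the square of a stationary set.
To obtain them, one labels the steps of walks on ordinals, makes all the walks associated with a block share a segment,
and arranges that the shared segment decides the value.
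We use such labeled walks to define convergence:
a block that is sent to a single point will lie in a neighborhood of that point.
A block meeting two closed sets then helps to produce a point of their intersection.

Hereafter, $\kappa$ is a regular uncountable cardinal and $\Gamma\s\kappa$ is a stationary set of nonzero limit ordinals.
For $\gamma<\kappa$, write $W_\gamma:=(\Gamma\cap(\gamma+1))\times\omega$.

\begin{defn}\label{merging} A \emph{merging transformation over $\Gamma$} is a sequence of maps
$\langle \mathbf t_\beta:W_\beta\rightarrow\omega\mid\beta\in\Gamma\rangle$ such that:
\begin{enumerate}
\item $\mathbf t_\beta(\alpha,j)\ge j$ for all $\beta\in\Gamma$ and $(\alpha,j)\in W_\beta$, with equality when $\alpha=\beta$;
\item for all $\delta<\beta$ in $\Gamma$, there is $\eta<\delta$ such that
$\mathbf t_\beta(x)=\mathbf t_\beta(\delta,\mathbf t_\delta(x))$ for every $x\in W_\delta\setminus W_\eta$;
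\item given $n<\omega$ and a pairwise disjoint family $\mathcal A$ of $\kappa$ many nonempty finite subsets of $\Gamma\times\omega$,
there are $k\in\omega\setminus n$ and a stationary $S\s\Gamma$ such that,
for all $\beta\in S$ and $\eta<\beta$, some $a\in\mathcal A$ satisfies
$$a\s W_\beta\setminus W_\eta\quad\text{and}\quad\mathbf t_\beta[a]=\{k\}.$$
\end{enumerate}
\end{defn}

\begin{thmb} There exists a merging transformation over $E^{\omega_2}_{\omega_1}$.
It induces a Dowker $P$-space $X$ of cardinality and weight $\aleph_2$ such that:
\begin{enumerate}
\item every subset of $X$ of size at most $\aleph_1$ lies in a clopen Lindel\"of subspace;
\item of any two disjoint closed subsets of $X$, one is Lindel\"of.
\end{enumerate}
\end{thmb}

Priority for the existence of a Dowker $P$-space of size $\aleph_2$ belongs to \cite{pspace}.
We have not compared the two constructions in detail, and they may overlap.
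Nothing from that preprint is used here; the proof of Theorem~A rests on Clauses (1) and (2).
The general plan of stacking $\omega$ many levels and making any two large closed sets meet goes back to de Caux \cite{decaux}.
It was carried out over nonreflecting stationary sets, from guessing principles, by Good \cite{good} and by Rinot and Shalev \cite{rs}.

When $\ch$ holds, Theorem~A is the result of \cite{jkr}.
When $\ch$ fails, we obtain it by attaching a countable dense set to $X$.
This can even be done inside the \v Cech--Stone compactification of the integers.

\begin{thmc} If $\ch$ fails, then there is a Dowker space $Z$ of size $\aleph_2$ with $\omega\s Z\s\beta\omega$.
In particular, $Z$ is separable and extremally disconnected.
\end{thmc}

Our last result explains why the construction takes place on $\omega_2$.

\begin{thmd} $\pfa$ implies that no stationary subset of $\omega_1$ carries a merging transformation.
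\end{thmd}

\subsection{Organization of this paper}
Section~\ref{warm} collects the background that we need and associates a topology with every merging transformation.
It ends with the proof of Theorem~D.

Section~\ref{secb} constructs the transformation and proves Theorem~B.

Section~\ref{seca} describes how to attach a countable dense set and proves Theorem~A.

Section~\ref{secc} proves Theorem~C.

\subsection{Remaining questions}
We do not know whether Theorem~C holds without its hypothesis.
Also, the spaces constructed here are not first countable,
so they do not address Rudin's question on first countable Dowker spaces.

\subsection{Notation and conventions}
We write $E^{\omega_2}_{\omega_1}$ for the set of ordinals below $\omega_2$ of cofinality $\omega_1$.
For an unbounded $\Delta\s\kappa$, $\acc^+(\Delta)$ is the club $\{\beta<\kappa\mid\sup(\Delta\cap\beta)=\beta>0\}$.
Note that $|W_\gamma|<\kappa$ for all $\gamma<\kappa$,
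and that every subset of $\Gamma\times\omega$ of size less than $\kappa$ is contained in some $W_\gamma$.

Normal spaces are assumed to be Hausdorff.
A \emph{$P$-space} is a space in which countable intersections of open sets are open.
A space has \emph{countable extent} iff all of its closed discrete subsets are countable.
The Boolean algebra of clopen subsets of a space $X$ is denoted by $\clop(X)$.

\section{Warming up}\label{warm}

\subsection{Walks on ordinals}\label{walks}
Fix $\langle C_\beta\mid 0<\beta<\omega_2\rangle$ such that $C_{\alpha+1}=\{\alpha\}$ for all $\alpha$,
and $C_\beta$ is a club in $\beta$ of order type $\cf(\beta)$ for every limit $\beta$.

\begin{defn}[Todorcevic, \cite{todacta}] Given $\alpha<\beta<\omega_2$, set $\beta_0:=\beta$,
and set $\beta_{i+1}:=\min(C_{\beta_i}\setminus\alpha)$ as long as $\beta_i>\alpha$.
The sequence decreases, so $\beta_n=\alpha$ for some $n>0$. Let
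\begin{itemize}
\item $\tr(\alpha,\beta):=\langle\beta_i\mid i<n\rangle$;
\item $\lambda(\alpha,\beta):=\max\{\sup(C_{\beta_i}\cap\alpha)\mid i<n\}$.
\end{itemize}
\end{defn}

The following is standard (cf.~\cite[\S2.1]{rz}).

\begin{fact}\label{split} Let $\delta\in E^{\omega_2}_{\omega_1}$ and $\delta<\beta<\omega_2$. Then $\lambda(\delta,\beta)<\delta$, and
$$\tr(\alpha,\beta)=\tr(\delta,\beta){}^\smallfrown\tr(\alpha,\delta)\quad\text{whenever }\lambda(\delta,\beta)<\alpha<\delta.$$
\end{fact}
\begin{proof} Let $\gamma$ be an entry of $\tr(\delta,\beta)$.
Then $C_\gamma\cap\delta$ is a proper initial segment of $C_\gamma$, so it is countable and hence bounded in $\delta$.
Thus $\lambda(\delta,\beta)<\delta$.
If $\lambda(\delta,\beta)<\alpha<\delta$, then $\min(C_\gamma\setminus\alpha)=\min(C_\gamma\setminus\delta)$ for every such $\gamma$.
So the walk from $\beta$ to $\alpha$ follows the walk from $\beta$ to $\delta$, and then continues from $\delta$.
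\end{proof}

\subsection{Two facts on Dowker spaces}

\begin{fact}[Dowker, \cite{dowker}]\label{criterion} A normal space is a Dowker space iff
it has a decreasing sequence of closed sets $\langle D_n\mid n<\omega\rangle$ with empty intersection
such that $\bigcap_{n<\omega}U_n\neq\emptyset$ for every choice of open sets $U_n\supseteq D_n$.
\end{fact}

\begin{fact}[Juh\'asz, Kunen and Rudin, \cite{jkr}]\label{chfact}
$\ch$ implies that there is a first countable, hereditarily separable Dowker space of size $\aleph_1$.
\end{fact}

\subsection{The topology of a transformation}\label{topology}
In this subsection, $\langle\mathbf t_\beta\mid\beta\in\Gamma\rangle$ is an arbitrary merging transformation over $\Gamma\s\kappa$.

\begin{defn}\label{space} Let $X:=\Gamma\times\omega$. For $(\beta,k)\in X$ and $n<\omega$, let
$$N(\beta,k):=\{x\in W_\beta\mid\mathbf t_\beta(x)=k\}\quad\text{and}\quad D_n:=\Gamma\times(\omega\setminus n).$$
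Let $\mathcal B$ be the algebra of subsets of $X$ generated by the sets $W_\gamma$ ($\gamma<\kappa$) and $N(\beta,k)$ ($(\beta,k)\in X$).
We equip $X$ with the topology having $\mathcal B$ as a base.
\end{defn}

\begin{lemma}\label{base} All members of $\mathcal B$ are clopen, and:
\begin{enumerate}
\item $\{N(\delta,m)\setminus W_\eta\mid\eta<\delta\}$ is a local base at $(\delta,m)$, for every $(\delta,m)\in X$;
\item $X$ is Hausdorff;
\item for every $n<\omega$, $D_n$ is closed, and it is disjoint from $N(\beta,k)$ whenever $k<n$.
\end{enumerate}
\end{lemma}
\begin{proof} The members of $\mathcal B$ are clopen since $\mathcal B$ is closed under complements.

(1) By Definition~\ref{merging}(1), the sets $N(\delta,m)\setminus W_\eta$ contain $(\delta,m)$, and they decrease with $\eta$.
So it suffices to show that, for every generator $B$ of $\mathcal B$,
one of these sets is either contained in $B$ or disjoint from $B$.

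$\br$ If $B=W_\gamma$ with $\gamma\ge\delta$, or $B=N(\delta,k)$ for some $k$, then any $\eta<\delta$ works.

$\br$ If $B=W_\gamma$ or $B=N(\gamma,k)$ with $\gamma<\delta$, then $\eta:=\gamma$ works.

$\br$ If $B=N(\beta,k)$ with $\beta>\delta$, then take $\eta$ as in Definition~\ref{merging}(2).
On $N(\delta,m)\setminus W_\eta$, the map $\mathbf t_\beta$ is constant with value $\mathbf t_\beta(\delta,m)$, so this $\eta$ works.

(2) Points with distinct first coordinates are separated by some $W_\gamma$.
For $m\neq k$, the clopen set $N(\delta,m)$ contains $(\delta,m)$ and omits $(\delta,k)$.

(3) By Definition~\ref{merging}(1), $N(\beta,k)\s\Gamma\times(k+1)$.
Hence $X\setminus D_n$ is the union of the open sets $N(\beta,k)$ with $\beta\in\Gamma$ and $k<n$.
\end{proof}

\begin{lemma}\label{meet} If $H,K\s X$ both have size $\kappa$,
then $\overline H\cap\overline K\cap D_n\neq\emptyset$ for every $n<\omega$.
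\end{lemma}
\begin{proof} Recursively choose $x_i\in H$ and $y_i\in K$, for $i<\kappa$, so that the sets $\{x_i,y_i\}$ are pairwise disjoint.
Apply Definition~\ref{merging}(3) to $n$ and this family, obtaining $k\ge n$ and $S$. Pick $\beta\in S$.
For every $\eta<\beta$, the set $N(\beta,k)\setminus W_\eta$ contains one of the sets $\{x_i,y_i\}$, so it meets both $H$ and $K$.
By Lemma~\ref{base}(1), $(\beta,k)\in\overline H\cap\overline K\cap D_n$.
\end{proof}

Theorem~D now follows from a well-known dichotomy.

\begin{fact}[Todorcevic; see {\cite[Chapter~8]{todbook}} and \cite{at}]\label{dichotomy} Assume $\pfa$.
Let $\mathcal N$ be a cover of a set $Y$ of size $\aleph_1$ by $\aleph_1$ many countable sets.
Then there is an uncountable $H\s Y$ such that either $H\cap N$ is finite for all $N\in\mathcal N$,
or every countable subset of $H$ is covered by finitely many members of $\mathcal N$.
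\end{fact}

\begin{prop} If $\pfa$ holds, then $\kappa\neq\omega_1$.
\end{prop}
\begin{proof} Suppose that $\kappa=\omega_1$. Let $H$ be given by Fact~\ref{dichotomy}
for $Y:=\Gamma\times\{0\}$ and the traces on $Y$ of the sets $N(\beta,k)$.

$\br$ If $H$ has finite intersection with every $N(\beta,k)$, then $H$ is closed.
As $H\cap D_1=\emptyset$, this contradicts Lemma~\ref{meet}.

$\br$ Otherwise, there is $n<\omega$ such that, for cofinally many $\gamma<\omega_1$,
$H\cap W_\gamma$ is covered by finitely many sets $N(\beta,k)$ with $k<n$.
These sets are closed and disjoint from $D_n$, and $W_\gamma$ is open, so $\overline H\cap W_\gamma\cap D_n=\emptyset$ for all such $\gamma$.
Thus $\overline H\cap D_n=\emptyset$, again contradicting Lemma~\ref{meet}.
\end{proof}

\section{Theorem~B}\label{secb}
From now on, $\kappa:=\omega_2$ and $\Gamma:=E^{\omega_2}_{\omega_1}$.

\subsection{The transformation}
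Splitting $\Gamma$ into countably many stationary sets, fix $h:\omega_2\rightarrow\omega$
such that $\Gamma_i:=\{\beta\in\Gamma\mid h(\beta)=i\}$ is stationary for every $i<\omega$.
We view $h$ as a labeling of the steps of the walks of Subsection~\ref{walks}.
In \cite{rz}, the labeled walk is decoded by an oscillation oracle.
For our purpose it suffices to take the largest label, a device familiar from Shelah's coloring theorems (cf.~\cite{sh572}).

\begin{defn}\label{deft} For $\alpha<\beta<\omega_2$, let
$$w(\alpha,\beta):=\max\{h(\gamma)\mid\gamma\in\im(\tr(\alpha,\beta))\},$$
and let $w(\beta,\beta):=0$. For $\beta\in\Gamma$, define $\mathbf t_\beta:W_\beta\rightarrow\omega$ via
$$\mathbf t_\beta(\alpha,j):=\max\{j,w(\alpha,\beta)\}.$$
\end{defn}

Since $\beta$ is the first entry of $\tr(\alpha,\beta)$, we have $w(\alpha,\beta)\ge h(\beta)$ whenever $\alpha<\beta$.

\begin{lemma}\label{cocycle} Let $\delta<\beta$ be in $\Gamma$. For every $x\in W_\delta\setminus W_{\lambda(\delta,\beta)}$,
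$$\mathbf t_\beta(x)=\max\{\mathbf t_\delta(x),w(\delta,\beta)\}=\mathbf t_\beta(\delta,\mathbf t_\delta(x)).$$
\end{lemma}
\begin{proof} Write $x=(\alpha,j)$, so that $\lambda(\delta,\beta)<\alpha\le\delta$. Then
$$w(\alpha,\beta)=\max\{w(\alpha,\delta),w(\delta,\beta)\}.$$
This follows from Fact~\ref{split} if $\alpha<\delta$, and from $w(\delta,\delta)=0$ if $\alpha=\delta$.
Taking the maximum with $j$ gives the first equality. The second is the definition of $\mathbf t_\beta$.
\end{proof}

\begin{thm}\label{exists} $\langle\mathbf t_\beta\mid\beta\in\Gamma\rangle$ is a merging transformation over $\Gamma$.
\end{thm}
\begin{proof} Clause~(1) of Definition~\ref{merging} is immediate.
Clause~(2) holds with $\eta:=\lambda(\delta,\beta)$, by Fact~\ref{split} and Lemma~\ref{cocycle}.

For Clause~(3), fix $n<\omega$ and a pairwise disjoint family $\mathcal A$ of $\aleph_2$ many nonempty finite subsets of $\Gamma\times\omega$.
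For $m<\omega$, let $\Delta_m$ be the set of all $\delta\in\Gamma$ such that,
for every $\eta<\delta$, some $a\in\mathcal A$ satisfies
$$a\s W_\delta\setminus W_\eta\quad\text{and}\quad\max(\mathbf t_\delta[a])\le m.$$

\begin{claim} There is $m\ge n$ for which $\Delta_m$ is stationary.
\end{claim}
\begin{proof} For every $\eta<\omega_2$, we have $|W_\eta|\le\aleph_1$,
so we may fix $a_\eta\in\mathcal A$ disjoint from $W_\eta$, and then $f(\eta)<\omega_2$ with $a_\eta\s W_{f(\eta)}$.
Let $\delta\in\Gamma$ be closed under $f$. Then $a_\eta\s W_\delta\setminus W_\eta$ for all $\eta<\delta$.
As $\cf(\delta)=\omega_1$, there is $m\ge n$ such that $\max(\mathbf t_\delta[a_\eta])\le m$ for cofinally many $\eta<\delta$.
So $\delta\in\Delta_m$. Thus $\bigcup_{m\ge n}\Delta_m$ is stationary, and hence so is one of its terms.
\end{proof}

Fix $m$ as in the claim, and consider the stationary set $T:=\Gamma_m\cap\acc^+(\Delta_m)$.
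Every $\beta\in T$ has cofinality $\omega_1$, so there is $k_\beta<\omega$ such that
$$\sup\{\delta\in\Delta_m\cap\beta\mid w(\delta,\beta)=k_\beta\}=\beta.$$
Note that $k_\beta\ge h(\beta)=m$. Fix $k\ge m$ for which $S:=\{\beta\in T\mid k_\beta=k\}$ is stationary.

To see that $k$ and $S$ work, let $\beta\in S$ and $\eta<\beta$.
Pick $\delta\in\Delta_m$ with $\eta<\delta<\beta$ and $w(\delta,\beta)=k$.
By Fact~\ref{split}, $\eta':=\max\{\eta,\lambda(\delta,\beta)\}$ is below $\delta$.
So there is $a\in\mathcal A$ with $a\s W_\delta\setminus W_{\eta'}$ and $\max(\mathbf t_\delta[a])\le m$.
Then $a\s W_\beta\setminus W_\eta$, and by Lemma~\ref{cocycle}, every $x\in a$ satisfies
$\mathbf t_\beta(x)=\max\{\mathbf t_\delta(x),k\}=k$.
\end{proof}

\subsection{The space}
For the rest of the paper, $X$, $\mathcal B$, $N(\beta,k)$ and $D_n$ are the objects that Definition~\ref{space}
associates with the transformation of Definition~\ref{deft}. Clearly, $|X|=|\mathcal B|=\aleph_2$.

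\begin{lemma}\label{lindelof} $X$ is a $P$-space, and $W_\gamma$ is Lindel\"of for every $\gamma<\omega_2$.
\end{lemma}
\begin{proof} The first assertion follows from Lemma~\ref{base}(1), since all members of $\Gamma$ have uncountable cofinality.
We prove the second by induction on $\gamma$.

$\br$ If $\gamma\notin\Gamma$, then $W_\gamma=\bigcup_{\eta<\gamma}W_\eta$,
and $\gamma$ is zero, a successor, or a limit of countable cofinality.
So $W_\gamma$ is a countable union of Lindel\"of sets.

$\br$ If $\gamma\in\Gamma$, then let $\mathcal U$ be an open cover of $W_\gamma$.
By Lemma~\ref{base}(1), for each $k<\omega$ there are $U_k\in\mathcal U$ and $\eta_k<\gamma$ with $N(\gamma,k)\setminus W_{\eta_k}\s U_k$.
Put $\eta:=\sup_{k<\omega}\eta_k$, so that $\eta<\gamma$.
Since $\mathbf t_\gamma$ is defined on the whole of $W_\gamma$, we have $W_\gamma=\bigcup_{k<\omega}N(\gamma,k)$.
Hence $W_\gamma\setminus W_\eta\s\bigcup_{k<\omega}U_k$.
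By the induction hypothesis, countably many members of $\mathcal U$ cover $W_\eta$ as well.
\end{proof}

\begin{lemma}\label{cover} Let $H$ and $K$ be disjoint closed subsets of $X$. Then:
\begin{enumerate}
\item one of $H,K$ is contained in $W_\gamma$ for some $\gamma<\omega_2$;
\item $X$ is covered by countably many members of $\mathcal B$, none of which meets both $H$ and $K$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) By Lemma~\ref{meet}, one of the two sets has size less than $\aleph_2$.

(2) Take $\gamma$ as in Clause~(1). The set $X\setminus W_\gamma$ belongs to $\mathcal B$ and misses one of $H,K$.
Every point of $W_\gamma$ has a neighborhood in $\mathcal B$ that misses one of $H,K$,
and by Lemma~\ref{lindelof}, countably many of these neighborhoods cover $W_\gamma$.
\end{proof}

We can now complete the proof of Theorem~B.

\begin{cor}\label{xdowker} $X$ is a Dowker $P$-space of cardinality and weight $\aleph_2$ that satisfies Clauses (1) and (2) of Theorem~B.
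\end{cor}
\begin{proof} The two clauses follow from Lemmas \ref{lindelof} and \ref{cover}(1).
The weight of $X$ is at most $|\mathcal B|=\aleph_2$.
It is no smaller, because the open cover $\{W_\gamma\mid\gamma<\omega_2\}$ has no subcover of size $\aleph_1$.

For normality, let $H$ and $K$ be disjoint closed sets, and let $\langle B_n\mid n<\omega\rangle$ be a cover as in Lemma~\ref{cover}(2).
Replacing $B_n$ by $B_n\setminus\bigcup_{m<n}B_m$, we may assume that it is a partition.
The union of the pieces that meet $H$ is then a clopen set that contains $H$ and misses $K$.

Finally, $\langle D_n\mid n<\omega\rangle$ is a decreasing sequence of closed sets with empty intersection.
Suppose that $U_n\supseteq D_n$ is open for each $n<\omega$.
The closed set $X\setminus U_n$ misses $D_n$, so by Lemma~\ref{meet} it has size at most $\aleph_1$.
Consequently, $\bigcap_{n<\omega}U_n\neq\emptyset$. By Fact~\ref{criterion}, $X$ is a Dowker space.
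\end{proof}

\section{Theorem~A}\label{seca}
In this section, we attach to $X$ a countable dense set of isolated points.
The use of an independent family for such a purpose is folklore.
Lemma~\ref{cover}(2) is what keeps the larger space normal.

\begin{defn} An \emph{attachment} is a Boolean homomorphism $\varphi:\mathfrak A\rightarrow\clop(X)$ such that:
\begin{itemize}
\item $\mathfrak A$ is a subalgebra of $\mathcal P(\omega)$ containing all finite sets;
\item $\varphi(A)=\emptyset$ for every finite $A\s\omega$;
\item $\mathcal B\s\im(\varphi)$.
\end{itemize}
Given an attachment, let $Z_\varphi$ be the disjoint union of $\omega$ and $X$.
For $A\in\mathfrak A$, write $\hat A:=A\cup\varphi(A)$.
The sets $\hat A$ form an algebra of subsets of $Z_\varphi$, and we take them as a base for its topology.
\end{defn}

\begin{lemma}\label{attach} For every attachment $\varphi:\mathfrak A\rightarrow\clop(X)$,
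$Z_\varphi$ is a separable Dowker space of countable extent, of cardinality $\aleph_2$, and of weight at most $|\mathfrak A|$.
\end{lemma}
\begin{proof} Write $Z:=Z_\varphi$. The assertions on cardinality and weight are clear.
For each $n<\omega$, the singleton $\{n\}$ is a basic clopen set, so $X$ is closed in $Z$.
Since $\mathcal B\s\im(\varphi)\s\clop(X)$, the subspace topology of $X$ is its original topology,
and any two points of $X$ are separated by a basic clopen subset of $Z$. Thus $Z$ is Hausdorff.
If $\hat A$ is nonempty, then so is $A$. Hence $\omega$ is dense in $Z$.

An uncountable subset of $Z$ has uncountable intersection with some $W_\gamma$,
and so it has an accumulation point, by Lemma~\ref{lindelof}. Thus $Z$ has countable extent.

\begin{claim} $Z$ is normal.
\end{claim}
\begin{proof} Let $H$ and $K$ be disjoint closed subsets of $Z$.
Apply Lemma~\ref{cover}(2) to $H\cap X$ and $K\cap X$.
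As $\mathcal B\s\im(\varphi)$, we obtain sets $A_n\in\mathfrak A$ ($n<\omega$)
such that $X=\bigcup_{n<\omega}\varphi(A_n)$ and no $\varphi(A_n)$ meets both $H$ and $K$.
Replacing $A_n$ by $A_n\setminus\bigcup_{m<n}A_m$ preserves these two properties
and makes the sets $\hat A_n$ pairwise disjoint. Put
$$U:=\bigcup\{\hat A_n\mid\varphi(A_n)\cap H\neq\emptyset\}\quad\text{and}\quad
V:=\bigcup\{\hat A_n\mid\varphi(A_n)\cap H=\emptyset\}.$$
These are disjoint open sets, with $H\cap X\s U$ and $K\cap X\s V$.
Since the points of $\omega$ are isolated, the sets
$$(U\setminus K)\cup(H\cap\omega)\quad\text{and}\quad(V\setminus H)\cup(K\cap\omega)$$
are open. They are disjoint, the first contains $H$, and the second contains $K$.
\end{proof}

By Corollary~\ref{xdowker}, $X\times[0,1]$ is not normal.
It is a closed subspace of $Z\times[0,1]$, so the latter is not normal either.
\end{proof}

Suppose now that $\ch$ fails, so that $|\mathcal B|\le2^{\aleph_0}$.
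By the Fichtenholz--Kantorovich theorem, we may fix an independent family $\langle A_B\mid B\in\mathcal B\rangle$ of subsets of $\omega$.
This means that
$$\bigcap_{B\in p}A_B\cap\bigcap_{B\in q}(\omega\setminus A_B)$$
is infinite for any two disjoint finite sets $p,q\s\mathcal B$.
Let $\mathfrak A_0$ be the subalgebra of $\mathcal P(\omega)$ generated by the sets $A_B$ and the finite sets.
Then $|\mathfrak A_0|=\aleph_2$, and modulo the finite sets, $\mathfrak A_0$ is freely generated by the sets $A_B$.
In other words:
\begin{itemize}
\item[$(\star)$] for every Boolean algebra $\mathbb B$ and every sequence $\langle b_B\mid B\in\mathcal B\rangle$ in $\mathbb B$,
there is a homomorphism from $\mathfrak A_0$ to $\mathbb B$ that sends each $A_B$ to $b_B$ and each finite set to zero.
\end{itemize}

We are in a position to prove Theorem~A.

\begin{cor} There is a separable, collectionwise normal Dowker space of countable extent whose cardinality and weight are at most $\aleph_2$.
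\end{cor}
\begin{proof} In a Hausdorff space of countable extent, every discrete family of nonempty closed sets is countable.
In a normal space, every countable discrete family of closed sets can be separated by disjoint open sets.
So collectionwise normality will follow from the other properties. There are two cases:

$\br$ If $\ch$ holds, then take the space of Fact~\ref{chfact}.
It has countable extent since it is hereditarily separable,
and it has weight at most $\aleph_1$ since it is first countable and of size $\aleph_1$.

$\br$ If $\ch$ fails, then by $(\star)$ there is a homomorphism $\varphi:\mathfrak A_0\rightarrow\clop(X)$
that vanishes on the finite sets and satisfies $\varphi(A_B)=B$ for all $B\in\mathcal B$.
This is an attachment, and by Lemma~\ref{attach}, $Z_\varphi$ is as required.
\end{proof}

\section{Theorem~C}\label{secc}
In this section, we assume that $\ch$ fails, and keep $\langle A_B\mid B\in\mathcal B\rangle$ and $\mathfrak A_0$ from Section~\ref{seca}.
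The translation argument in the next proof is van Douwen's method for embedding $P$-spaces in $\beta\omega$ (see \cite{vanmill}).
Dow and van Mill \cite{dvm} used such an embedding of Rudin's space, into a larger compact space,
to obtain an extremally disconnected Dowker space.

\begin{lemma}\label{total} There is an attachment whose domain is $\mathcal P(\omega)$.
\end{lemma}
\begin{proof} Let $G$ be the compact group of all functions from $\mathcal B$ to $\mathbb Z/2\mathbb Z$,
and let $\mathbb R_G$ be the complete Boolean algebra of its regular open subsets.
For $B\in\mathcal B$ and $i<2$, write $G_{B,i}:=\{g\in G\mid g(B)=i\}$.
By $(\star)$, there is a homomorphism from $\mathfrak A_0$ to $\mathbb R_G$ that vanishes on the finite sets and sends each $A_B$ to $G_{B,1}$.
By Sikorski's extension theorem, it extends to a homomorphism $r:\mathcal P(\omega)\rightarrow\mathbb R_G$.

Fix an ultrafilter $u$ on $\mathbb R_G$ that contains $G_{B,0}$ for every $B\in\mathcal B$.
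For $x\in X$, let $g_x\in G$ be given by $g_x(B)=1$ iff $x\in B$. For $A\s\omega$, define
$$\varphi(A):=\{x\in X\mid r(A)+g_x\in u\}.$$
Translation by $g_x$ is an automorphism of $\mathbb R_G$,
so $\varphi$ is a homomorphism from $\mathcal P(\omega)$ to $\mathcal P(X)$. It vanishes on the finite sets, because $r$ does.
For $B\in\mathcal B$, the set $r(A_B)+g_x$ equals $G_{B,0}$ if $x\in B$, and equals $G_{B,1}$ otherwise.
Hence $\varphi(A_B)=B$. It remains to prove the following.

\begin{claim} For every $A\s\omega$, $\varphi(A)$ is clopen in $X$.
\end{claim}
\begin{proof} As $G$ is ccc, some countable union $O$ of basic open sets is a dense subset of $r(A)$.
Let $J\s\mathcal B$ be the countable set of coordinates that these basic sets mention.
Then $O$ is invariant under translation by any $g\in G$ that vanishes on $J$.
The same is true of $r(A)$, which is the interior of $\overline O$.
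So whether $x\in\varphi(A)$ depends only on $g_x\restriction J$.
The members of $J$ are clopen and $X$ is a $P$-space, so the map $x\mapsto g_x\restriction J$ is locally constant.
Therefore, both $\varphi(A)$ and its complement are open.
\end{proof}
This shows that $\varphi$ is an attachment.
\end{proof}

\begin{cor} There is a Dowker space $Z$ of size $\aleph_2$ with $\omega\s Z\s\beta\omega$.
\end{cor}
\begin{proof} Let $\varphi$ be given by Lemma~\ref{total}. By Lemma~\ref{attach}, $Z_\varphi$ is a Dowker space of size $\aleph_2$.
Define $e:Z_\varphi\rightarrow\beta\omega$ via $e(z):=\{A\s\omega\mid z\in\hat A\}$.
Each $e(z)$ is an ultrafilter, and $e(n)$ is the principal ultrafilter at $n$ for every $n<\omega$.
The map $e$ is injective because $Z_\varphi$ is Hausdorff.
The preimage of the basic clopen set $\{p\in\beta\omega\mid A\in p\}$ is exactly $\hat A$,
so $e$ is a homeomorphism onto its image. Thus $Z:=\im(e)$ is as required.
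\end{proof}

Since $Z$ is a dense subspace of the extremally disconnected space $\beta\omega$, it is extremally disconnected.
This completes the proof of Theorem~C.

\end{document}
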